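\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathrm e}
\newcommand{\I}{\mathrm i}
\newcommand{\GG}{\mathcal G}
\newcommand{\SL}{\mathrm{SL}_2(\C)}
\newcommand{\PSL}{\mathrm{PSL}_2(\C)}
\DeclareMathOperator{\Tr}{Trace}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gm}{gm}
\DeclareMathOperator{\Li}{Li}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title[The volume conjecture for surface diffeomorphisms]{The volume conjecture for surface diffeomorphisms:\\ asymptotics and counterexamples}
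\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bonahon, Wong and Yang conjectured that the trace of the skein algebra intertwiner of a pseudo-Anosov diffeomorphism grows at a rate given by the volume of its mapping torus. We obtain an asymptotic formula for this trace for every pseudo-Anosov diffeomorphism of the one-puncture torus or of the four-puncture sphere. Its leading coefficient is an explicit finite sum. For the one-puncture torus we deduce that the conjecture holds for every such diffeomorphism, at all but finitely many characters of the geometric component. We also show that the conjecture is false in general: it fails at the hyperbolic character of the diffeomorphism $LLRR$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The Volume Conjecture of Kashaev and Murakami-Murakami \cite{Ka, MM} predicts that the volume of a hyperbolic knot complement can be read from the growth of its colored Jones polynomials. Bonahon, Wong and Yang \cite{BWY1} proposed a counterpart for a pseudo-Anosov diffeomorphism $\phi$ of a surface $S$, with mapping torus $M_\phi$.

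Their data is a $\phi$--invariant irreducible $\SL$--character $[r]$ of $\pi_1(S)$, together with $\phi$--invariant numbers $\theta_v$ such that $\Tr r(\alpha_v)=-\E^{\theta_v}-\E^{-\theta_v}$ for a loop $\alpha_v$ around each puncture $v$. For $n$ odd and $q=\E^{2\pi\I/n}$, the character $[r]$ and the weights $p_v=\E^{\theta_v/n}+\E^{-\theta_v/n}$ determine an irreducible representation $\rho$ of the Kauffman bracket skein algebra of $S$. Let $\Lambda_n$ be an intertwiner between $\rho$ and $\rho\circ\phi_*$, with $|\det\Lambda_n|=1$.

\begin{con}[{\cite[Conjecture 6]{BWY1}}]\label{con:BWY}
If $[r]$ lies in the same component of the fixed point set of $\phi$ as a hyperbolic character, then
\begin{equation}\label{eq:conj}
\lim_{n\to\infty}\frac1n\log|\Tr\Lambda_n|=\frac1{4\pi}\vol(M_\phi).
\end{equation}
\end{con}

The article \cite{BWY1} identifies $\Lambda_n$ with an intertwiner of Chekhov-Fock algebras, and turns its trace into a state sum. The conjecture is proved for the figure-eight knot complement in \cite{BWY2}; see \cite{PW, BB} for variations on that case. One-puncture torus bundles subject to a condition on their volume are announced in \cite{BWY1} (see also the account in \cite{PW}). Pandey \cite{Pa} treats generic characters of four-puncture sphere bundles whose volume is within twice the volume of the regular ideal tetrahedron of the maximum allowed by their number of tetrahedra. Garoufalidis and Yu \cite{GY} relate the invariant of one-puncture torus bundles to the 1--loop invariant at roots of unity, and study its asymptotics numerically.

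We need no hypothesis on the volume. A \emph{geometric component} is an irreducible component $\mathcal X_0$ of the fixed point set of $\phi$ that contains a hyperbolic character. For the one-puncture torus it is a curve, and $\phi$ is an element of $\mathrm{SL}_2(\Z)$. Set $L=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $R=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$.

\begin{thm}\label{thm:false}
Conjecture~{\upshape\ref{con:BWY}} is false for the one-puncture torus.
\begin{enumerate}
\item Let $\phi=LLRR$, let $[r]$ be a hyperbolic character and let $\theta_v=2\pi\I$. Then \eqref{eq:conj} holds along one odd class of $n$ modulo $4$, while the upper limit is strictly smaller along the other one.
\item Let $\phi=(LLR)^3$. There are an irreducible $[r]\in\mathcal X_0$ and a number $\theta_v$ for which the upper limit over all odd $n$ is strictly smaller than $\vol(M_\phi)/4\pi$.
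\end{enumerate}
\end{thm}

These examples are exceptional, as the next statement shows. In it, characters are irreducible and we leave aside the character of the quaternion group, which is a singular point of its level surface for the puncture trace.

\begin{thm}\label{thm:true}
Let $\phi$ be any pseudo-Anosov diffeomorphism of the one-puncture torus. The following hold for all choices of $\theta_v$.
\begin{enumerate}
\item Equation \eqref{eq:conj} holds for all $[r]\in\mathcal X_0$ outside of a finite set independent of $\theta_v$.
\item For every $[r]\in\mathcal X_0$, we have $|\Tr\Lambda_n|=O\big(\E^{n\vol(M_\phi)/4\pi}\big)$.
\item If the trace of $\phi$ is odd, then \eqref{eq:conj} holds for every $[r]\in\mathcal X_0$.
\item At a hyperbolic character, \eqref{eq:conj} holds along at least one odd class of $n$ modulo $4$, and hence with $\limsup$ in place of $\lim$. It holds as stated if $\phi\not\equiv\mathrm{Id}\bmod 2$.
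\end{enumerate}
\end{thm}

Both theorems come from one formula. Call $[r]$ \emph{nondegenerate} if it is irreducible, has no nontrivial sign-reversal symmetry, and is associated to a periodic edge weight system for the ideal triangulation sweep given by the word in $L$ and $R$ of $\phi$. These are the hypotheses of \cite[Theorem 16]{BWY1}. They hold on a Zariski open set of fixed points that contains the hyperbolic characters \cite[\S 3.2]{BWY1}.

\begin{thm}\label{thm:main}
Let $\phi$ be a pseudo-Anosov diffeomorphism of the one-puncture torus or of the four-puncture sphere, and let $[r]$ be nondegenerate. There are $\epsilon>0$ and explicit numbers $c_n\geq0$, depending on $n$ only modulo $4$, such that
$$
|\Tr\Lambda_n|=\E^{n\vol(M_\phi)/4\pi}\Big(c_n\big(1+O(1/n)\big)+O(\E^{-\epsilon n})\Big).
$$
\end{thm}

Up to a positive factor, $c_n$ is a state sum of the same kind at a root of unity of order $4$ or $2$. A dual root of unity is what one expects from quantum modularity \cite{GZ} and from the evaluation of state integrals at rational points \cite{GK}.

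We write down the two state sums in \S\ref{sect:sum}. Their terms are in general exponentially larger than the sum, which is the main difficulty. In \S\ref{sect:volume} we bound the volume of approximate solutions to the gluing equations, including those that degenerate. In \S\ref{sect:asymptotics} we write the state sum as the integral of a cohomology class, and use this bound to push the class down a gradient flow until only the hyperbolic saddle points remain. A related homological treatment of one-dimensional state integrals is due to Fantini and Wheeler \cite{FW}. The contours that detect the saddle points are those attached to angle structures in \cite{AK, BGP}. Theorems~\ref{thm:true} and \ref{thm:false} are proved in \S\ref{sect:torus} and \S\ref{sect:examples}, and \S\ref{sect:general} lists what remains open.

\section{The trace as a state sum}\label{sect:sum}

\subsection{A state sum and its dual}

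Fix a word $\phi_1\phi_2\cdots\phi_N$ in which both $L$ and $R$ occur, with indices modulo $N$. Let $V_0$ be the volume of the one-puncture torus bundle with this monodromy. Set $\epsilon_k=-1$ if $\phi_k=L$ and $\epsilon_k=1$ if $\phi_k=R$, and define
$$
g_k=1+\tfrac{\epsilon_k+\epsilon_{k+1}}2,\qquad \delta_k=\tfrac{\epsilon_k-\epsilon_{k+1}}2,\qquad (G\zeta)_k=g_k\zeta_k-\epsilon_k\zeta_{k-1}-\epsilon_{k+1}\zeta_{k+1}.
$$
Then $G$ is a symmetric integer matrix, and $g_k\equiv\delta_k\bmod2$. We write $W^{G_k}=W_k^{g_k}W_{k-1}^{-\epsilon_k}W_{k+1}^{-\epsilon_{k+1}}$.

Let $U,A\in\C^N$ and $\Theta\in\C$ satisfy
\begin{equation}\label{eq:data}
(1+\E^{U_k+A_k})(1+\E^{U_k-A_k})\,\E^{\delta_k\Theta}=\E^{(GU)_k}\qquad\text{for all }k,
\end{equation}
and set
$$
M_k^m(\zeta)=(1+\E^{\zeta_k+A_k/m})(1+\E^{\zeta_k-A_k/m})\,\E^{\delta_k\Theta/m-(G\zeta)_k}.
$$
Let $\nu>0$ be even and let $n$ be coprime to $\nu$. With $e_k$ the standard basis of $\Z^N$, define functions $f$ and $\widetilde f$ on $\Z^N$ by $f(0)=\widetilde f(0)=1$ and
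\begin{equation}\label{eq:f}
\frac{f(j+e_k)}{f(j)}=M_k^n\Big(\frac{U-2\pi\I\nu(j+\frac12e_k)}n\Big),\quad
\frac{\widetilde f(s+e_k)}{\widetilde f(s)}=M_k^\nu\Big(\frac{U-2\pi\I n(s+\frac12e_k)}\nu\Big).
\end{equation}
These relations are compatible because $G$ is symmetric. The ratios are nonzero because $n+\nu$ is odd and $\E^{U_k\pm A_k}\neq-1$. By \eqref{eq:data}, the product of $n$ (respectively $\nu$) consecutive ratios is $1$. So $f$ is defined on $(\Z/n)^N$ and $\widetilde f$ on $(\Z/\nu)^N$. Note that $\widetilde f$ depends on $n$ only modulo $2\nu$.

For $h\colon(\Z/m)^N\to\C^*$, let $\gm(h)$ be the geometric mean of $|h|$, and set
$$
Z(h)=\frac{\left|\sum_j h(j)\right|}{m^{N/2}\gm(h)}.
$$
Adding an element of $2\pi\I\Z^N$ to $U$ only translates and rescales $f$ and $\widetilde f$, so it changes neither $Z(f)$ nor $Z(1/\widetilde f)$.

\begin{thm}\label{thm:analytic}
For fixed $\nu$ there is $\epsilon>0$ such that, as $n\to\infty$,
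$$
Z(f)=\E^{nV_0/\pi\nu}\Big(C\,Z(1/\widetilde f)\big(1+O(1/n)\big)+O(\E^{-\epsilon n})\Big),
$$
uniformly on compact sets of solutions of \eqref{eq:data}. Here $C>0$ is the continuous function of $\Theta$ given by \eqref{eq:C}.
\end{thm}

The proof occupies \S\S\ref{sect:volume}--\ref{sect:asymptotics}.

\subsection{The intertwiner}

Let $[r]$ be nondegenerate. We attach data $(\nu,U,A,\Theta)$ to it, using the fact that the signs of the $\theta_v$ do not affect $\Lambda_n$.

For the one-puncture torus, write $\phi=\pm\phi_1\cdots\phi_N$ and let $(a_k,b_k,c_k)$ be the edge weights of \cite[Lemma 27]{BWY1}. Choose the sign of $\theta=\theta_v$ so that $\E^\theta=a_kb_kc_k$. Let $W_k=a_k^{-1}$ be the weight of the edge removed at the $k$--th diagonal exchange. We take
\begin{equation}\label{eq:torusdata}
\nu=4,\qquad \E^{U_k}=W_k,\qquad A_k=2\pi\I,\qquad\Theta=\theta.
\end{equation}
Then \eqref{eq:data} reads $(1+W_k)^2\E^{\delta_k\theta}=W^{G_k}$. This is what remains of the exchange relations after eliminating $b_k$ and $c_k$, so its solutions $(W,\E^\theta)$ are exactly the periodic edge weight systems.

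For the four-puncture sphere, the image of $\phi$ in $\mathrm{PSL}_2(\Z)$ gives the word, and $\vol(M_\phi)=2V_0$ (see \cite{Gu}). The sweep consists of tetrahedral triangulations, and each step exchanges two opposite edges. Choose the signs so that $-\E^{\theta_v}$ is the eigenvalue of $r(\alpha_v)$ singled out by the edge weights. For an edge $\gamma$ joining $v_1$ to $v_2$, with $v_3$ and $v_4$ the other punctures, set $A(\gamma)=\frac12(\theta_{v_1}+\theta_{v_2}-\theta_{v_3}-\theta_{v_4})$. If $\gamma$ is removed at step $k$, we take
$$
\nu=2,\qquad A_k=A(\gamma),\qquad \E^{U_k+A_k}=\text{weight of }\gamma,\qquad\Theta=\tfrac12\textstyle\sum_v\theta_v.
$$

The next statement is a symmetric form of the state sums of \cite[\S4]{BWY1} and \cite{Pa}.

\begin{prop}\label{prop:sum}
In both cases \eqref{eq:data} holds, and $|\Tr\Lambda_n|=Z(f)$.
\end{prop}

\begin{proof}
By \cite[Theorem 16]{BWY1}, we may take for $\Lambda=\Lambda_n$ the Chekhov-Fock intertwiner with puncture weights $h_v=\E^{2\theta_v/n}$. Through the coordinate changes, the generators of all the triangulations of the sweep act on $\C^n$. Set $Q=q^{\nu/2}$, $h=\E^{\Theta/n}$ and $P_k(T)=(1+\E^{A_k/n}T)(1+\E^{-A_k/n}T)$.

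For the torus, let $X_k,Y_k,Z_k$ be the generators of the $k$--th triangulation and set $\mathbf W_k=X_k^{-1}$. By \cite[\S4]{BWY1}, we have $X_kY_k=Q^2Y_kX_k$ and its cyclic permutations, $X_kY_kZ_k=Qh$, and
\begin{align*}
\mathbf W_k&=Y_{k-1},&Y_k&=P_k(Q\mathbf W_k)X_{k-1}&&\text{if }\phi_k=L,\\
\mathbf W_k&=Z_{k-1},&Y_k&=P_k(Q\mathbf W_k)Y_{k-1}&&\text{if }\phi_k=R.
\end{align*}
Also $\Lambda\mathbf W_k\Lambda^{-1}=\mathbf W_{k+N}$.

For the sphere, the generators of two opposite edges have a central quotient $X_\gamma X_{\gamma'}^{-1}$, which we claim is $\E^{2A(\gamma)/n}$. The squares of these two numbers agree by the definition of the $h_v$. Their $n$--th powers therefore agree up to a sign. This sign does not depend on the lift of the character to $\SL$, and is continuous on the connected space $(\C^*)^6$ of edge weights. It is $+$ for positive weights, where there is a lift with four negative peripheral traces. The claim follows as $n$ is odd. Thus $\E^{-A(\gamma)/n}X_\gamma$ depends only on the pair $\{\gamma,\gamma'\}$. By the exchange formulas of \cite[\S3.3]{BWY1} and the $\phi$--invariance of the $\theta_v$, these three operators satisfy the same relations as $X_k,Y_k,Z_k$.

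Eliminating $Y$ and $Z$, in each of the four cases for $\phi_k\phi_{k+1}$, gives
\begin{equation}\label{eq:operator}
\mathbf W_k\mathbf W_{k+1}=Q^{2\epsilon_{k+1}}\mathbf W_{k+1}\mathbf W_k,\qquad
\mathbf W_{k-1}^{\epsilon_k}\mathbf W_{k+1}^{\epsilon_{k+1}}=\frac{(Q\mathbf W_k)^{g_k}}{h^{\delta_k}P_k(Q\mathbf W_k)}.
\end{equation}
So $\mathbf W_k$ has the simple eigenvalues $\E^{U_k/n}Q^{-2j}$ for $j\in\Z/n$, with spectral projections $\Pi_k(j)$. The trace of $\Lambda$ is the sum of the numbers
$$
f'(j)=\Tr\big(\Pi_1(j_1)\cdots\Pi_N(j_N)\Lambda\big).
$$
The first relation in \eqref{eq:operator} gives
$$
\mathbf W_{k-1}^{\epsilon_k}\Pi_k(j_k)\mathbf W_{k+1}^{\epsilon_{k+1}}=\Pi_k(j_k+1)\mathbf W_{k-1}^{\epsilon_k}\mathbf W_{k+1}^{\epsilon_{k+1}}.
$$
Insert this in the trace and use the second relation. We find that $f'$ satisfies the recursion \eqref{eq:f} of $f$.

Choose eigenbases for the $\mathbf W_k$, the $(N+1)$--st being the image of the first under $\Lambda$, and let $B_k$ be the matrix of the $(k+1)$--st basis in the $k$--th. Then $\Lambda=B_1\cdots B_N$ and $f'(j)=\prod_kB_k(j_k,j_{k+1})$. By \eqref{eq:operator}, $B_k$ is the Fourier matrix $(Q^{\pm2jj'})$ multiplied on both sides by invertible diagonal matrices. Hence $f'$ does not vanish, and its periodicity gives \eqref{eq:data}. Moreover $|\det B_k|^{1/n}=\sqrt n\,\gm(B_k)$. Since $|\det\Lambda|=1$, we get $n^{N/2}\gm(f')=1$, and so $|\Tr\Lambda|=Z(f')=Z(f)$.
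\end{proof}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:analytic} and Proposition~\ref{prop:sum}, with $c_n=C\,Z(1/\widetilde f)$. For the torus, Lemma~\ref{lem:dual} will show that $c_n$ depends only on $n$ modulo $4$.

\section{Volumes of approximate solutions}\label{sect:volume}

\subsection{Angle structures and volume rigidity}

For $w\in\R^N$, consider the three angles
$$
\pi-w_k,\qquad\tfrac12(Gw)_k,\qquad w_k-\tfrac12(Gw)_k.
$$
If they are nonnegative, we call $w$ \emph{admissible at $k$} and let $\mathcal V_k(w)$ be the volume of the ideal tetrahedron with these angles. If $w_k=\pi$ and $w_{k\pm1}\in[0,\pi]$, then $w$ is admissible at $k$.

\begin{thm}[Gu\'eritaud and Futer \cite{Gu}]\label{thm:GF}\
\begin{enumerate}
\item Among the $w$ that are admissible at every $k$, the concave function $\sum_k\mathcal V_k$ has a unique maximum point $w^0$. All angles of $w^0$ are positive, and the maximum is $V_0$.
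\item Suppose that both letters occur in $\phi_{a+1}\cdots\phi_b$. Stack the layers of two tetrahedra given by the steps $a+1,\dots,b-1$ of the sweep of the four-puncture sphere. Fold the bottom sphere along the two edges created at step $a$, and the top sphere along the two edges to be removed at step $b$. The result is a hyperbolic two-bridge link complement. Its volume is $2\sum_{a<k<b}\mathcal V_k(w)$ for some $(w_a,\dots,w_b)$ that is admissible at these $k$ and has $w_a=w_b=\pi$.
\end{enumerate}
\end{thm}

The parameters of \cite[\S5]{Gu} are half of ours, and the second part is in Futer's appendix. Let $D$ be the Bloch-Wigner dilogarithm, which is continuous on $\mathbb{CP}^1$ and vanishes on $\mathbb{RP}^1$.

\begin{thm}[Francaviglia \cite{Fr}]\label{thm:rigid}
If shapes $z_k\in\C-\{0,1\}$ solve the edge equations of an ideal triangulation of a cusped hyperbolic manifold $M$, then $|\sum_kD(z_k)|\leq\vol(M)$. Equality holds only if their holonomy is discrete and faithful.
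\end{thm}

For $\zeta=x+\I y\in\C^N$ with all $|y_k|<\pi$, define
$$
\Psi(\zeta)=2\sum_k\Li_2(-\E^{\zeta_k})+\tfrac12\,\zeta\cdot G\zeta,\qquad\partial_k\Psi=(G\zeta)_k-2\log(1+\E^{\zeta_k}).
$$
By the definition of $D$,
\begin{equation}\label{eq:ImPsi}
\Im\Psi(\zeta)=2\sum_kD(-\E^{\zeta_k})+\sum_kx_k\Im\partial_k\Psi(\zeta).
\end{equation}

Let $-W^0_k$ be the point of the upper half-plane that forms with $0$ and $1$ a triangle with angles $\pi-w^0_k$ at $0$ and $\frac12(Gw^0)_k$ at $1$. Let $\zeta^0_k=\log|W_k^0|-\I w^0_k$. Then $\zeta^0$ is a critical point of $\Psi$. Indeed $\Im\partial_k\Psi(\zeta^0)=0$ by construction, and by the law of sines the real part is $-2\,\partial_k\sum_l\mathcal V_l(w^0)=0$. In particular, $\Im\Psi(\zeta^0)=2V_0$.

On the plane $\Gamma=\zeta^0+\R^N$, the matrix $\Im\Psi''$ is diagonal and positive. So $\zeta^0$ is a nondegenerate critical point, and is the strict global minimum of $\Im\Psi$ on $\Gamma$. The constant of Theorem~\ref{thm:analytic} is
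\begin{equation}\label{eq:C}
C=\big|\det\Psi''(\zeta^0)\big|^{-1/2}\,\big|\E^{-\Theta\,\delta\cdot\zeta^0/2\pi\I\nu}\big|.
\end{equation}

\subsection{Degenerating solutions}

A \emph{Farey sequence} is a sequence of pairs $(u_k,u_k')$, for $k\in\Z$, such that
$$
(u_k,u_k')=\begin{cases}(u_{k-1}+u_{k-1}',\,u_{k-1}')&\text{if }\phi_k=L,\\(u_{k-1},\,u_{k-1}+u'_{k-1})&\text{if }\phi_k=R.\end{cases}
$$
Its return map $\phi_N\cdots\phi_1$ has the same trace as $\phi_1\cdots\phi_N$. We denote its eigenvalues by $\lambda^{\pm1}$, with $\lambda>1$.

\begin{lem}\label{lem:tropical}
Every real solution of $2\max(x_k,0)=(Gx)_k$, on an interval of indices, has the form $x_k=|u_k|-|u_k'|$ for a real Farey sequence.
\end{lem}

\begin{proof}
The identity $|u+u'|+|u-u'|=2\max(|u|,|u'|)$ shows that these are solutions. A solution is determined by two consecutive values, which prescribe the differences between $|u_k|$, $|u_k'|$ and $|u_k+u_k'|$. Any differences are realized by three nonnegative numbers of which the largest is the sum of the other two, and therefore by some $(u_k,u_k')$.
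\end{proof}

\begin{prop}\label{prop:volume}
Let $W^{(i)}\in(\C^*)^N$ converge to $W\in(\mathbb{CP}^1)^N$. Suppose that
$$
\big(1+W^{(i)}_k\big)^2\big(W^{(i)}\big)^{-G_k}\to1\qquad\text{for every $k$ with }W_k\neq-1.
$$
Then $\sum_kD(-W_k)<V_0$, unless $W=W^0$.
\end{prop}

\begin{proof}
Suppose first that no $W_k$ is $-1$. If $\log|W^{(i)}|$ were unbounded, a limit of its normalizations would be a nonzero periodic solution of the equation of Lemma~\ref{lem:tropical}. Some nonzero $(u_k,u_k')$ would then be periodic up to sign, which is impossible as $\lambda>1$. So $W$ is a solution in $(\C-\{0,-1\})^N$ of $(1+W_k)^2=W^{G_k}$. It comes from a periodic edge weight system with $a_kb_kc_k=1$.

Give the $k$--th tetrahedron of the torus bundle the shape $-W_k$ along its diagonals. By the exchange formulas, an edge is created with weight $W_k^{-1}$, its weight is divided by each shape parameter that it meets as a side, and it is removed with weight $W_l$. The product of the shape parameters around it is therefore $1$, and Theorem~\ref{thm:rigid} gives $\sum_kD(-W_k)\leq V_0$. In case of equality the holonomy is discrete and faithful. It then determines the shapes, because each cusp group has a unique fixed point. The sign of the volume fixes the orientation, so $W=W^0$.

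Now suppose that some $W_k$ is $-1$. Let $a<b$ be consecutive integers among those with $W_a=W_b=-1$. We claim that
\begin{equation}\label{eq:gap}
\sum_{a<k<b}D(-W_k)\leq\sum_{a<k<b}\mathcal V_k(w)
\end{equation}
for some $(w_a,\dots,w_b)$ that is admissible at these $k$ and has $w_a=w_b=\pi$. If the left side is zero, we can take all $w_k=\pi$. There are three cases.

\emph{Case 1: $W_k\in\{0,\infty\}$ for some $a<k<b$.} Normalizing $\log|W^{(i)}|$ on this interval gives a nonzero solution $x_k=|u_k|-|u_k'|$ with $x_a=x_b=0$. Once $u_k=u_k'\neq0$, the two entries never again have the same modulus. Hence $u_a=-u_a'$, and one entry vanishes at the index $a+1$. It stays zero until a step makes the entries equal, and this step must be $b$. Thus $x_k\neq0$ for all $a<k<b$. All these $W_k$ are $0$ or $\infty$, and the left side of \eqref{eq:gap} is zero.

In the remaining cases, $(1+W_k)^2=W^{G_k}$ holds in $\C^*$ for $a<k<b$.

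\emph{Case 2: $\phi_{a+1}=\dots=\phi_b$.} Inverting the $W_k$ if necessary, we can assume that this letter is $L$. Choose square roots $S_k$ of the $W_k$ with $S_{k-1}S_{k+1}=1+S_k^2$. The number $2\cos\alpha=(1+S_k^2+S_{k+1}^2)/S_kS_{k+1}$ is independent of $k$. We have $S_{k-1}+S_{k+1}=2S_k\cos\alpha$ and $S_{a+1}=2S_a\cos\alpha$, so that $S_k=S_a\sin((k-a+1)\alpha)/\sin\alpha$. Now $S_b^2=S_a^2$ gives $\sin((b-a)\alpha)\sin((b-a+2)\alpha)=0$. So $\alpha$ and the $W_k$ are real, and the left side of \eqref{eq:gap} is zero.

\emph{Case 3: both letters occur in $\phi_{a+1}\cdots\phi_b$.} The $W_k$ define edge weights on the spheres of Theorem~\ref{thm:GF}(2), equal on opposite edges and with $a_kb_kc_k=1$. Give both tetrahedra of the $k$--th layer the shape $-W_k$. On a folded sphere the two fold edges have weight $-1$. The other four edges, which become identified, have weights with product $1$. The same count as above then gives the edge equations of the link complement. So \eqref{eq:gap} follows from Theorems~\ref{thm:rigid} and \ref{thm:GF}(2).

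Concatenating these sequences gives a $w\in\R^N$ that is admissible at every $k$ and has a zero angle. By Theorem~\ref{thm:GF}(1), $\sum_kD(-W_k)\leq\sum_k\mathcal V_k(w)<V_0$.
\end{proof}

\section{Asymptotics of the state sum}\label{sect:asymptotics}

We now prove Theorem~\ref{thm:analytic}. Fix the class of $n$ modulo $2\nu$, so that $\widetilde f$ is independent of $n$. Set $\hbar=2\pi\I\nu/n$, and abbreviate $[c]=\E^{nc/2\pi\nu}$. Thus $|\E^{\Psi/\hbar}|=[\Im\Psi]$.

\subsection{The quantum dilogarithm}

Faddeev's quantum dilogarithm is the meromorphic function with
$$
\log\Phi_n(\zeta)=\int_{\R+\I0}\frac{\E^{-\I\zeta t/\pi}\,dt}{4t\sinh t\,\sinh(\nu t/n)}\qquad\text{for }|\Im\zeta|\leq\pi.
$$
Its poles lie on $\I(\pi,\infty)$ and its zeros on $-\I(\pi,\infty)$, all at odd multiples of $\pi\I/n$. It satisfies
\begin{equation}\label{eq:Faddeev}
\frac{\Phi_n(\zeta-\hbar/2)}{\Phi_n(\zeta+\hbar/2)}=1+\E^\zeta,\qquad\frac{\Phi_n(\zeta-\pi\I)}{\Phi_n(\zeta+\pi\I)}=1+\E^{n\zeta/\nu};
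\end{equation}
see \cite[Appendix A]{AK}. Replacing $\sinh(\nu t/n)$ by $\nu t/n$ turns the integral into $\Li_2(-\E^\zeta)/\hbar$. Near the real axis, $1/\sinh u-1/u=O(\min(|u|,|u|^{-1}))$. Therefore
\begin{equation}\label{eq:Li}
\log\Phi_n(\zeta)=\Li_2(-\E^\zeta)/\hbar+O(1)
\end{equation}
on compact subsets of the closed strip $|\Im\zeta|\leq\pi$. The error is $O(1/n)$ on compact subsets of the open strip.

For $\zeta\in\C^N$ and $s\in\Z^N$, set $\tau_k=\E^{n\zeta_k/\nu}$ and
$$
F(\zeta)=\E^{(\frac12\zeta\cdot G\zeta-\frac\Theta n\delta\cdot\zeta)/\hbar}\prod_k\Phi_n\big(\zeta_k+\tfrac{A_k}n\big)\Phi_n\big(\zeta_k-\tfrac{A_k}n\big),\qquad F^s(\zeta)=F(\zeta-2\pi\I s).
$$
Near $\zeta^0$ we have
\begin{equation}\label{eq:WKB}
F=\E^{\Psi/\hbar}\big(\E^{-\Theta\,\delta\cdot\zeta/2\pi\I\nu}+O(1/n)\big).
\end{equation}
The function $F$ is finite and nonzero on $(U+2\pi\I\Z^N)/n$, and \eqref{eq:Faddeev} gives
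\begin{gather}
F^s(U/n-\hbar j)=F(U/n)\,f(j)\,\widetilde f(s),\label{eq:interp}\\
F^{s+e_k}=c\,\tau^{-G_k}(1+c'\tau_k)(1+c''\tau_k)\,F^s.\label{eq:wall}
\end{gather}
Here $c,c',c''\in\C^*$ depend on $s$ and $k$, but not on $n$.

\begin{lem}\label{lem:gm}
$|F(U/n)|\gm(f)\gm(\widetilde f)=1+O(1/n)$.
\end{lem}

\begin{proof}
For $j\in(\Z/n)^N$ write $-\nu j=j'+ns$, with all $|j_k'|<n/2$. The left side of \eqref{eq:interp} is then $F((U+2\pi\I j')/n)$. Each such $j'$ occurs once, and $s$ is equidistributed modulo $\nu$ up to $O(1/n)$. So it suffices to show that the mean of $\log|F((U+2\pi\I j')/n)|$ is $O(1/n)$.

For the exponential factor this follows from the symmetry $j'\mapsto-j'$. For the other factors, the integral formula gives $\prod_{|l|<n/2}\Phi_n((u+2\pi\I l)/n)=\Phi_1(u)$, which is finite and nonzero at $u=U_k\pm A_k$.
\end{proof}

\subsection{A sheaf of integrands}

Let $X=(\C/2\pi\I\nu\Z)^N$. For $\zeta=x+\I y$, let $s$ be determined by $-\pi\leq y_k-2\pi s_k<\pi$; we say that $\zeta$ is in the \emph{box} $s$. Define
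$$
\GG_\zeta=F^s\cdot(\mathcal R_1\otimes\dots\otimes\mathcal R_N),
$$
where $\mathcal R_k=\C[\tau_k^{\pm1}]$ if $x_k=0$, and where $\mathcal R_k$ is obtained from this ring by inverting all $1+c\tau_k$ with $c\in\C^*$ if $x_k\neq0$. By \eqref{eq:wall}, an element of $\GG_\zeta$ also belongs to the nearby stalks. This defines a sheaf $\GG$ on $X$, which does not depend on $n$. For large $n$, an element of $\GG_\zeta$ is a holomorphic function on a neighborhood of $\zeta$ independent of $n$.

Every element of $\GG_\zeta$ has an expansion $\sum_mc_mF^s\tau^m$. It is in increasing powers of $\tau_k$ if $x_k<0$, in decreasing powers if $x_k>0$, and finite in $\tau_k$ if $x_k=0$.

To measure these terms, stratify $X$ by the sets
$$
X_K=\{\zeta\in X;\ \E^{\zeta_k}=-1\text{ exactly when }k\in K\},\qquad K\subset\{1,\dots,N\}.
$$
Let $\widehat X_K$ be the covering space of $X_K$ formed by the pairs $(\zeta,(E_k)_{k\notin K})$ with $\E^{E_k}=\E^{(G\zeta)_k}(1+\E^{\zeta_k})^{-2}$. Define on it the \emph{height}
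$$
H(\zeta,E)=2\sum_kD(-\E^{\zeta_k})+\sum_{k\notin K}x_k\Im E_k.
$$
We place the term $F^s\tau^m$ at the point with $E_k=\partial_k\Psi(\zeta-2\pi\I s)+2\pi\I m_k$, extending $\Psi$ by continuity to the walls of the box. By \eqref{eq:ImPsi}, its height is $\Im\Psi(\zeta-2\pi\I s)+2\pi\,m\cdot x$. In particular,
$$
dH=\Im\sum_{k\notin K}E_k\,d\zeta_k.
$$

On the wall between the boxes $s$ and $s+e_k$, Equation \eqref{eq:wall} has the following consequence.
\begin{itemize}
\item[$(*)$] If $x_k\neq0$, a term for one box expands into terms for the other box. The leading one lies at the same point of $\widehat X_K$. The heights of the others are lower by positive multiples of $2\pi|x_k|$.
\end{itemize}
Indeed, the factor $\tau^{-G_k}$ accounts for the jump of $G(\zeta-2\pi\I s)$. The logarithm in $\partial_k\Psi$ jumps only when $x_k>0$, and this is accounted for by the leading factor $\tau_k^2$. If $x_k=0$, all terms in \eqref{eq:wall} have the same height.

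The height of an element of $\GG_\zeta$ is the largest height of its nonzero terms. By $(*)$, it is upper semicontinuous in $\zeta$. Over a small neighborhood of $\zeta$, only finitely many nonzero terms are higher than any given level. Moreover,
\begin{equation}\label{eq:bound}
\text{an element of height $<c$ at $\zeta$ is $O([c])$ on a neighborhood of $\zeta$.}
\end{equation}
This follows from \eqref{eq:Li}, after applying the second equation in \eqref{eq:Faddeev} to those factors $\Phi_n$ whose argument is below the strip.

\subsection{The state sum as an integral}

By a \emph{form} we mean a compactly supported smooth differential form with coefficients in $\GG$. Locally it is a finite sum $\sum P_i\otimes\eta_i$ with $P_i$ in $\GG$, and $d$ acts on the $\eta_i$. The de Rham complex with coefficients in any sheaf of vector spaces is a fine resolution of it, so these forms compute $H^*_c(X;\GG)$.

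For an $N$--form $\omega$ and large $n$, set
$$
I(\omega)=\int_X\omega\wedge d\zeta,\qquad d\zeta=d\zeta_1\wedge\dots\wedge d\zeta_N.
$$
Let $\omega_s$ be the coefficient of the term $F^s\tau^0$, which is an ordinary form on the open box $s$, and set
$$
\beta_s(\omega)=\int_{\Gamma+2\pi\I s}\omega_s.
$$
By Stokes' theorem, $I$ and the $\beta_s$ vanish on exact forms.

\begin{lem}\label{lem:period}
There is a closed $N$--form $\omega$ such that
$$
I(\omega)=\pm\hbar^NF(U/n)\sum_jf(j),\qquad\beta_s(\omega)=\pm1/\widetilde f(s),
$$
where the last sign is independent of $s$.
\end{lem}

\begin{proof}
Let $T_k=1-\E^{-U_k/\nu}\tau_k$. The common zeros of the $T_k$ in $X$ are the points $U/n-\hbar j$, for $j\in(\Z/n)^N$. At a point with $x=0$ the $T_k$ form a regular sequence, and elsewhere one of them is invertible. So their Koszul complex resolves the sheaf $\GG/(T_1,\dots,T_N)$, which is supported on $\{x=0\}$. By \eqref{eq:interp} and \eqref{eq:wall}, the classes of the $F^s/\widetilde f(s)$ define a global section of this quotient.

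Using a partition of unity, lift this section to a $0$--form $\omega^\emptyset$. The exactness of the Koszul complex then provides, inductively, forms $\omega^J$ of degree $|J|$ for $J\subset\{1,\dots,N\}$ with
$$
d\omega^J=\sum_{k\notin J}\pm T_k\,\omega^{J\cup\{k\}},
$$
where the signs are the Koszul signs. The last one, $\omega=\omega^{\{1,\dots,N\}}$, is closed because the top Koszul differential is injective.

We have $\omega=\pm d\omega^{\{2,\dots,N\}}/T_1$. By the Cauchy-Pompeiu formula,
$$
I(\omega)=\pm\hbar\int_{T_1=0}\omega^{\{2,\dots,N\}}\wedge d\zeta_2\wedge\dots\wedge d\zeta_N.
$$
On $\{T_1=0\}$ we have $\omega^{\{2,\dots,N\}}=\pm d\omega^{\{3,\dots,N\}}/T_2$, and so on. After $N$ steps we get $\pm\hbar^N\sum_j\omega^\emptyset(U/n-\hbar j)$. The first formula now follows from \eqref{eq:interp}.

For $\beta_s$, apply Stokes' theorem to the two halves $\pm x_1>0$ of $\Gamma+2\pi\I s$. The two expansions of $1/T_1$ differ by $\sum_{m\in\Z}(\E^{-U_1/\nu}\tau_1)^m$. So $\pm\beta_s(\omega)$ is the integral over $\{x_1=0\}$ of the constant term of $\omega^{\{2,\dots,N\}}/F^s$ evaluated at $T_1=0$. After $N$ steps we get the value of $\omega^\emptyset/F^s$ at $x=0$ and $T=0$, which is $1/\widetilde f(s)$.
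\end{proof}

\subsection{Lowering the height}

Give $X_K$ and $\widehat X_K$ the complete metric
$$
\sum_{k\notin K}\frac{|d\zeta_k|^2}{\ell_k^2},\qquad\ell_k=\sqrt{1+x_k^2}\;\frac{|1+\E^{\zeta_k}|}{1+\E^{x_k}}.
$$
For $s\in(\Z/\nu)^N$, let $\widehat\zeta^s=(\zeta^0+2\pi\I s,0)\in\widehat X_\emptyset$. These are critical points of height $2V_0$.

\begin{lem}\label{lem:PS}
If a sequence in $\widehat X_K$ satisfies $\|dH\|\to0$ and $\liminf H\geq2V_0$, then $K=\emptyset$ and a subsequence converges to some $\widehat\zeta^s$.
\end{lem}

\begin{proof}
We have $\ell_kE_k\to0$ for $k\notin K$. We can assume that each $\E^{\zeta_k}$ converges to some $W_k\in\mathbb{CP}^1$. Since $x_k=O(\ell_k)$, the height converges to $2\sum_kD(-W_k)$. If $W_k\neq-1$, then $\ell_k$ is bounded below and $E_k\to0$. Proposition~\ref{prop:volume} gives $W=W^0$, and the lemma follows.
\end{proof}

By the Morse lemma with parameters, there are coordinates $(a,b)\in\R^N\times\R^N$ on a small neighborhood of $\zeta^0$ in which
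$$
\Im\Psi=2V_0+|a|^2-|b|^2,\qquad\Gamma=\{b=0\}.
$$
Translate this chart to each $\widehat\zeta^s$. By Lemma~\ref{lem:PS}, we can fix $\epsilon>0$ such that $\|dH\|$ is bounded below on $\{H\geq2V_0-2\epsilon\}$ outside of these charts, in every $\widehat X_K$. We also require that the charts contain $\{|a|^2,|b|^2\leq3\epsilon\}$. Set $c_0=2V_0-\epsilon$.

As in \cite[\S3]{Mi}, replace $H$ in the charts by $H'=H-\mu(|b|^2+2|a|^2)$, where $\mu(0)>\epsilon$, $\mu=0$ on $[2\epsilon,\infty)$ and $-1<\mu'\leq0$. Set $H'=H$ elsewhere. The only critical points of $H'$ in the charts are the $\widehat\zeta^s$, and they now lie below $c_0$. So there are $\kappa,\gamma_0>0$ with
\begin{equation}\label{eq:gradient}
\|dH'\|\geq\kappa\quad\text{on }\{H'\geq c_0-\gamma_0\},\text{ in every }\widehat X_K.
\end{equation}
For the rest of this subsection, heights are measured with $H'$. Let $\GG'\subset\GG$ be the subsheaf of germs of height $<c_0$.

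\begin{prop}\label{prop:lower}
Every closed $N$--form is cohomologous to a form with coefficients in $\GG'$.
\end{prop}

\begin{proof}
It suffices to show that $H^N_c(X;\GG/\GG')=0$. By the long exact sequences of the stratification, it suffices to show that $H^N_c(X_K;\GG/\GG')=0$ for each $K$.

So let $\omega$ be an $N$--form on $X_K$ such that $d\omega$ has height $<c_0$. We must lower the height of $\omega$ below $c_0$ by adding exact forms. By compactness, $\omega$ has height $<c_1$ for some $c_1>c_0$. After decreasing $\gamma_0$, we can assume that $d\omega$ has height $<c_0-\gamma_0$.

Let $Y$ be the open neighborhood of radius $2(c_1-c_0+\gamma_0)/\kappa$ of the support of $\omega$. It is relatively compact in $X_K$ because the metric is complete. Choose a small $\varrho>0$ such that, on $Y$, each $\zeta_k$ with $k\notin K$ is at Euclidean distance at least $\varrho$ from $\pi\I+2\pi\I\Z$. Over $Y$, use the terms $F^s\tau^m$ on the enlarged boxes $|y_k-2\pi s_k|<\pi+\varrho/2$, for $k\notin K$. Where two enlarged boxes overlap in the $k$--th coordinate, we have $|x_k|\geq\varrho/2$ and $H'=H$. So the secondary terms in $(*)$ are lower by at least $\pi\varrho$.

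The terms placed at a point of $\widehat X_K$ span a vector space, which is a line if $K=\emptyset$. Identifying terms across the walls by their leading coefficients makes these spaces into a local system $\mathcal E$ on $\widehat X_K$. Fix $\gamma=\min(\gamma_0,\pi\varrho)$.

If a form is supported in $Y$ and has height $<c$, then by $(*)$ its coefficients agree on the overlaps at all heights above $c-\gamma$. They define an $\mathcal E$--valued form on $\{H'>c-\gamma\}$, which we call its \emph{symbol}. The symbol commutes with $d$, and its support is relatively compact in $\{H'<c\}$. Conversely, an $\mathcal E$--valued form over $Y$ with compact support in $\{c-\gamma<H'<c\}$ is the symbol of a form of height $<c$, supported in the projection of that support. To see this, cut it by a partition of unity subordinate to the enlarged boxes, and read each piece as a finite sum of terms $F^s\tau^m$.

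Suppose now that $\omega$ has height $<c$ with $c>c_0$, and that the $\gamma/\kappa$--neighborhood of its support is in $Y$. Its symbol $\widehat\omega$ is closed. Let $\psi_t$ be the flow of $\xi=-\nabla H'/\|\nabla H'\|^2$. By \eqref{eq:gradient} and completeness, the backward flow is defined for all time on $\{H'>c-\gamma\}$, and has speed at most $1/\kappa$. On this set, let
$$
\widehat\eta=\int_0^\gamma\xi\mathbin{\lrcorner}(\psi_t)_*\widehat\omega\,dt.
$$
Cartan's formula gives $d\widehat\eta=\widehat\omega-(\psi_\gamma)_*\widehat\omega=\widehat\omega$. Multiply $\widehat\eta$ by a function of $H'$ that is $1$ above $c-\frac34\gamma$ and $0$ near $c-\gamma$. Lift the product to a form $\eta$. Then $\omega-d\eta$ has height $<c-\gamma/2$, and its support is within $\gamma/\kappa$ of that of $\omega$.

This step does not change $d\omega$, so it can be repeated. After at most $2(c_1-c_0)/\gamma+1$ steps the height is below $c_0$. The support has moved by at most $(2(c_1-c_0)+\gamma)/\kappa$, so all steps take place in $Y$.
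\end{proof}

\subsection{The contribution of the saddle points}

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
By Proposition~\ref{prop:lower}, we can assume that the form $\omega$ of Lemma~\ref{lem:period} has coefficients in $\GG'$. Let $B_s$ be the block $\{|a|^2\leq\frac32\epsilon,\ |b|^2\leq2\epsilon\}$ around $\zeta^0+2\pi\I s$. The heights $H$ and $H'$ differ only for the term $F^s\tau^0$ over $B_s$. Hence \eqref{eq:bound} gives
$$
I(\omega)=\sum_s\int_{B_s}\omega_s\wedge F^sd\zeta+O([c_0]).
$$

The closed form $\omega_s$ is supported in the union of $\{H<c_0\}$ and $\{|b|^2+2|a|^2\leq2\epsilon\}$. This has two consequences. On $B_s$, it is supported in $\{|a|^2\leq\epsilon\}$. On $\Gamma+2\pi\I s$, where $H\geq2V_0$, it is supported in $B_s$. Its integral over the disk $\{b=0\}$ of $B_s$ is therefore $\beta_s(\omega)$.

Let $\chi$ be an $N$--form in the variable $a$, with integral $1$ and support in $\{|a|^2<\epsilon\}$. By the Poincar\'e lemma with compact vertical supports \cite[Proposition 6.16]{BT}, we have $\omega_s=\beta_s(\omega)\chi+d\eta$ on $B_s$, where $\eta$ vanishes near $|a|^2=\frac32\epsilon$. On the face $|b|^2=2\epsilon$ we have $H\leq2V_0-\epsilon/2$. By Stokes' theorem, $d\eta$ contributes $O([2V_0-\epsilon/2])$. For the same reason, the integral of $F^sd\zeta$ over a disk on which $a$ is constant is independent of $a$, up to the same error. Thus
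$$
I(\omega)=\pm J_n\sum_s\frac1{\widetilde f(s)}+O([2V_0-\epsilon/2]),\qquad J_n=\int_{a=0,\ |b|^2\leq2\epsilon}F\,d\zeta.
$$
The integral $J_n$ is exactly the same for all $s$, because $F^s$ is a translate of $F$. By \eqref{eq:WKB} and the saddle point method,
$$
|J_n|=(2\pi|\hbar|)^{N/2}\,C\,[2V_0]\,\big(1+O(1/n)\big).
$$
By Lemmas~\ref{lem:gm} and \ref{lem:period}, $Z(f)=n^{-N/2}|\hbar|^{-N}\gm(\widetilde f)\,|I(\omega)|\,(1+O(1/n))$. Since $2\pi/n|\hbar|=1/\nu$, this is the required formula.

For a compact family of data, run the same argument with scalars replaced by continuous functions of the parameter. In the rings $\mathcal R_k$, invert the $1+c\tau_k$ where $c$ vanishes nowhere. The spaces $\widehat X_K$ and the heights do not depend on the data, so all estimates are uniform.
\end{proof}

\section{The case of the one-puncture torus}\label{sect:torus}

\subsection{The dual state sum}

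We use the data \eqref{eq:torusdata}, and set $\iota=\I^n$ and $\eta=-\E^{\theta/2}$. Let
$$
\mathcal S=\big\{S\in\C^N;\ S_k^2=W_k\text{ and }(1+W_k)\,\eta^{\delta_k}=S^{G_k}\text{ for all }k\big\}.
$$
Let $\mathcal K$ be the set of $t\in\{0,1\}^N$ with $Gt\equiv0\bmod2$. The solutions of this recursion are the sequences $t_k=u_k+u_k'$, for $(u_k,u_k')$ a Farey sequence modulo $2$. So $\mathcal K$ has one element if the trace of $\phi$ is odd, four elements if $\phi\equiv\mathrm{Id}\bmod2$, and two elements otherwise.

\begin{lem}\label{lem:dual}
If $\mathcal S$ is empty, then $Z(1/\widetilde f)=0$. Otherwise, choose $U$ so that $S=\E^{U/2}$ is any given element of $\mathcal S$, and set
$$
\xi_k=\frac{\E^{((GU)_k-\delta_k\theta)/4}}{1-\iota S_k},\qquad\chi_t=\iota^{-t\cdot Gt/2}\prod_{t_k=1}\xi_k\quad\text{for }t\in\mathcal K.
$$
Then
\begin{equation}\label{eq:dual}
Z(1/\widetilde f)=\prod_k|\xi_k|^{-1/2}\,\Big|\sum_{t\in\mathcal K}\chi_t\Big|,\qquad\xi_k^2=(-1)^{\delta_k}\frac{1+\iota S_k}{1-\iota S_k}.
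\end{equation}
Replacing $\iota$ by $-\iota$ inverts each $|\xi_k|$ and each $\chi_t$.
\end{lem}

\begin{proof}
Here $M_k^4(\zeta)=(1+\E^{2\zeta_k})\E^{\delta_k\theta/4-(G\zeta)_k}$. With $S_k=(-1)^{s_k}\E^{U_k/2}$, two steps of \eqref{eq:f} give
$$
\widetilde f(s+2e_k)/\widetilde f(s)=(1+W_k)\,\eta^{\delta_k}S^{-G_k},
$$
which is $\pm1$ by \eqref{eq:data}. So the sum of $1/\widetilde f$ over a class modulo $2$ vanishes unless $S\in\mathcal S$, in which case it has $2^N$ equal terms. If the class of $0$ survives, the surviving classes are those of $\mathcal K$.

By \eqref{eq:f}, we have $1/\widetilde f(t)=\chi_t$ for $t\in\mathcal K$, and $|1/\widetilde f(s)|=\prod_{s_k\text{ odd}}|\xi_k|$ for all $s$. This gives the first formula. The other statements follow from $\E^{((GU)_k-\delta_k\theta)/2}=(-1)^{\delta_k}(1+S_k^2)$, and from $\delta\cdot t\equiv t\cdot Gt\equiv0\bmod2$ for $t\in\mathcal K$.
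\end{proof}

\begin{rem}
For the hyperbolic character of $LR$ with $\theta=0$, we get $c_n^2=(2\pm\sqrt3)/3$. This agrees with the constants $\frac1{\sqrt2}\big(1\pm\frac1{\sqrt3}\big)$ of \cite{GY}. The cancellation observed in \cite[\S2]{BWY1} outside of the geometric component is the case where $\mathcal S$ is empty. The cancellations of Theorem~\ref{thm:false} are different, and take place between the $\chi_t$.
\end{rem}

\subsection{Hyperbolic characters}\label{subsect:hyp}

\begin{proof}[Proof of Theorem~\ref{thm:true}(4)]
The weights of a hyperbolic character are $W^0$ or its complex conjugate, according to orientation conventions. Conjugating $W$ and $\theta$ while replacing $\iota$ by $-\iota$ preserves \eqref{eq:dual}, so we can assume that $W=W^0$.

Here $\eta=\pm1$. The row sums of $G$ are congruent to the $\delta_k$ modulo $2$, and $\zeta^0$ is a critical point of $\Psi$. Hence $S=\eta\,\E^{\zeta^0/2}$ belongs to $\mathcal S$. The $\Im S_k$ are nonzero and of the same sign, so the $|\xi_k|$ are all greater than $1$ or all less than $1$. Thus $\chi_0=1$, and $|\chi_t|\neq1$ for $t\neq0$.

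If $|\mathcal K|\leq2$, it follows that $\sum\chi_t\neq0$. If $|\mathcal K|=4$, suppose that the sum vanishes for both values of $\iota$, so that $\sum\chi_t=\sum\chi_t^{-1}=0$. The quartic polynomial with roots $\chi_t$ is then even. As $1$ is a root, so is $-1$, which is a contradiction. We conclude with Theorem~\ref{thm:main}.
\end{proof}

\subsection{Generic characters}

We test the dual sum at the point where the hyperbolic structure collapses to Sol geometry. Take a positive Farey sequence with $(u_{k+N},u'_{k+N})=\lambda(u_k,u_k')$. A check of the four cases for $\phi_k\phi_{k+1}$ shows that
\begin{equation}\label{eq:Sol}
W_k=-(u_k/u_k')^2,\qquad\E^\theta=-1
\end{equation}
is a periodic edge weight system. It also shows that $S_k=\eta\,u_k/u_k'$ belongs to $\mathcal S$, for both values $\eta=\pm\I$.

\begin{lem}\label{lem:Sol}
At the point \eqref{eq:Sol}, $Z(1/\widetilde f)\neq0$ for every $n$ and every choice of $\theta$.
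\end{lem}

\begin{proof}
Here $\xi_k^2$ is real, and $|\xi_k|^{\pm2}=(u_k+u_k')/|u_k-u_k'|>1$ with a sign independent of $k$. This settles the case $|\mathcal K|\leq2$.

Suppose that $\phi\equiv\mathrm{Id}\bmod2$. Its trace is then $2$ modulo $4$, so $\lambda\geq3+2\sqrt2$. The numbers $u_k$, $u_k'$, $u_k+u_k'$ are the values of a linear form on the three edge vectors of the $k$--th triangulation, one in each nonzero class modulo $2$. Step $k$ replaces the value $|u_k-u_k'|$ by $u_k+u_k'$ within one class. So the product of the ratios $(u_k+u_k')/|u_k-u_k'|$ over the steps in one class telescopes to $\lambda$.

A nonzero $t\in\mathcal K$ is supported on the steps of two of the three classes. Hence $\chi_t$ is $\lambda^{\pm1}$ times a fourth root of unity, with the same exponent for all $t\neq0$. A sum of three fourth roots of unity has modulus between $1$ and $3$. Since $\lambda>3$, we get $\sum\chi_t\neq0$.
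\end{proof}

\begin{lem}\label{lem:component}
The point \eqref{eq:Sol} lies on an irreducible curve $\mathcal C$ of periodic edge weight systems. All but finitely many characters of $\mathcal X_0$ are associated to points of $\mathcal C$.
\end{lem}

\begin{proof}
For arbitrary $(u_0,u_0')$, the weights \eqref{eq:Sol} are those obtained by sending the vertices of the lattice triangulation of the plane to $\C$ by a linear form. Their holonomy consists of translations, so their character is trivial. They form a curve in the surface $a_0b_0c_0=-1$. The return map of the sweep preserves this curve, and has derivative $\lambda^{-2}$ along it at our point. It also preserves the form $d\log a_0\wedge d\log b_0$ on the surface, so its other eigenvalue is $\lambda^2$.

Near our point, the periodic edge weight systems therefore form a smooth curve with coordinate $\theta$. Let $\mathcal C$ be the corresponding irreducible component. Its characters near our point lift to a nonconstant family of $\SL$--characters through the trivial one. These lifts are $\phi$--invariant, since the other lifts are near the other central characters.

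At the trivial character, the differential of $\phi$ on the character variety $\C^3$ has eigenvalues $\lambda^2$, $1$, $\lambda^{-2}$. So the fixed point set is locally contained in one smooth curve. It remains to see that $\mathcal X_0$ contains a central character, since multiplying by that character reduces us to the trivial one.

Heusener, Porti and Su\'arez \cite{HPS} construct a family of hyperbolic cone structures on the closed torus bundle, with cone angle $\alpha\in(0,2\pi)$ along the orbit of the puncture. As $\alpha\to2\pi$ these collapse to the base circle, and the holonomy character of the fiber tends to a central one. The holonomies are smooth points of the character variety of $M_\phi$ by \cite{HK}, and they tend to the complete structure as $\alpha\to0$ by \cite{Ko}. They therefore lie on the geometric component, which concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:true}(1)]
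For each class of $n$, the sum $\sum_s1/\widetilde f(s)$ is a regular function on the finite cover of $\mathcal C$ defined by the $\E^{U_k/4}$ and $\E^{\theta/4}$. Every component of this cover has a point over \eqref{eq:Sol}. By Lemma~\ref{lem:Sol}, the function has finitely many zeros. All but finitely many characters of $\mathcal X_0$ are nondegenerate, so Lemma~\ref{lem:component} and Theorem~\ref{thm:main} give the result.
\end{proof}

\subsection{Degenerate characters}

\begin{proof}[Proof of Theorem~\ref{thm:true}(2) and (3)]
Put $([r],\theta)$ at the center of a small holomorphic disk $z\mapsto([r_z],\theta_z)$ of data, with $[r_z]\in\mathcal X_0$. We can arrange that, for $z\neq0$, the character $[r_z]$ is nondegenerate and has edge weights that depend holomorphically on $z$.

For each $n$, this disk lies in the Azumaya locus of the skein algebra (see \cite[Theorem 3]{BWY1} and \cite{FKL1, FKL2}). The skein algebra therefore defines a holomorphic bundle of matrix algebras over it, on which $\phi$ acts. As the base is a disk, we can choose the intertwiners $\Lambda_n(z)\in\mathrm{SL}_n(\C)$ holomorphically. Set
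$$
h_n(z)=\E^{-nV_0/4\pi}\Tr\Lambda_n(z).
$$
By the uniformity in Theorem~\ref{thm:analytic}, the $h_n$ are uniformly bounded on the boundary circle, and hence on the disk. This proves (2).

Suppose that the trace of $\phi$ is odd. Then $G$ is invertible modulo $2$, so $\mathcal S$ and $\mathcal K$ each have one element. Along each class of $n$ modulo $4$, $|h_n|/C$ converges on the punctured disk to a bounded function. By Lemma~\ref{lem:dual} the product of these two functions is $1$, so both are bounded below. Every limit of the normal family $(h_n)$ is therefore nonzero at $0$. So $|h_n(0)|$ is bounded below for large $n$, which proves (3).
\end{proof}

\section{Two counterexamples}\label{sect:examples}

This section proves Theorem~\ref{thm:false}.

\medskip\noindent\textsc{Example 1.} For $\phi=LLRR$ we have $\delta=(0,-1,0,1)$ and
$$
G\zeta=(\zeta_2+\zeta_4,\ \zeta_1+\zeta_2-\zeta_3,\ 2\zeta_3-\zeta_2-\zeta_4,\ \zeta_1-\zeta_3+\zeta_4).
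$$
The principal logarithm of $\big({-1}-\I,\ -\I,\ \frac{-1-\I}2,\ -\I\big)$ is a critical point of $\Psi$ with all $y_k\in(-\pi,0)$. It gives a critical point of the concave function $\sum\mathcal V_k$, so it is $\zeta^0$.

As in \S\ref{subsect:hyp}, we can take $U=\zeta^0$. Let $\theta=2\pi\I$, so that $\eta=1$ and $\E^{U/2}\in\mathcal S$, and let $\iota=\I$. Set
$$
\sigma=\E^{\pi\I/4},\qquad z=2^{1/4}\E^{\pi\I/8},\qquad\beta=1+\sqrt2.
$$
Then $z^2=\sqrt2\,\sigma$ and $\iota S=(z,\sigma,z/\sqrt2,\sigma)$. We find
$$
\xi_1=\frac1{\sigma(1-z)},\qquad\xi_3=\frac1{z-\sigma},\qquad\xi_2\xi_4=\frac{1-\I}{(1-\sigma)^2}=\I\beta.
$$
The nonzero elements of $\mathcal K$ are $(1,0,1,0)$, $(1,1,0,1)$ and $(0,1,1,1)$, with $t\cdot Gt=2$, $6$ and $0$. Therefore
$$
\sum_t\chi_t=1-\I\xi_1\xi_3-\beta\xi_1+\I\beta\xi_3.
$$
After division by $\xi_1\xi_3$, this is
\begin{multline*}
\sigma(1-z)(z-\sigma)-\I-\beta(z-\sigma)+\I\beta\sigma(1-z)\\
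=z\big(\sigma+\I-\beta(1+\I\sigma)\big)+\I\big(\beta(\sqrt2-1)-1\big)=0.
\end{multline*}
So $c_n=0$ for this class of $n$. By Theorem~\ref{thm:main}, the upper limit along this class is at most $\vol(M_\phi)/4\pi-\epsilon$. By Theorem~\ref{thm:true}(4), Equation \eqref{eq:conj} holds along the other class. This proves Theorem~\ref{thm:false}(1).

\medskip\noindent\textsc{Example 2.} For the word $LLR$, the equations of $\mathcal S$ are
$$
S_2S_3=1+S_1^2,\qquad(1+S_2^2)(1+S_3^2)=S_1^2,\qquad\eta=\frac{(1+S_2^2)S_3}{S_1S_2}.
$$
So $W_2$ and $W_3$ are the roots of
$$
T^2+(W_1^2+W_1+2)\,T+(1+W_1)^2.
$$
The discriminant $W_1(W_1-1)(W_1^2+3W_1+4)$ is not a square, so these edge weight systems form an irreducible curve. By \S\ref{subsect:hyp}, it contains the hyperbolic one. The projection from $\SL$--characters to $\PSL$--characters is finite, so every character of this curve lifts to the geometric component of $LLR$. This is also a geometric component for $(LLR)^3$.

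The nonzero element of $\mathcal K$ is $t=(0,1,1)$, with $t\cdot Gt=0$. We have
$$
\chi_t=\frac{S_1}{(1-\iota S_2)(1-\iota S_3)},\qquad\chi_t+\chi_t^{-1}=\frac{2(1-S_2S_3)}{S_1}=-2S_1.
$$
Take $S_1=-\frac12$, and choose $\theta$ with $\eta=-\E^{\theta/2}$. Then $\chi_t=\E^{\pm\pi\I/3}$. For $\phi=(LLR)^3$, repeat this solution three times. Now $\mathcal K=\{0,(t,t,t)\}$, and the sum in \eqref{eq:dual} is $1+\chi_t^3=0$ for both values of $\iota$.

It remains to check that this character is nondegenerate. The numbers $W_2$ and $W_3$ are the roots of $16T^2+37T+25$, and it follows that
$$
\E^\theta=\frac{W_3(1+W_2)}{W_2(1+W_3)}\neq\pm1.
$$
So the puncture trace is not $\pm2$, and the character is irreducible. An irreducible character with a sign-reversal symmetry is dihedral. All its peripheral subgroups would then have the same two fixed points in $\mathbb{CP}^1$, whereas an ideal triangle needs three distinct ones. Theorem~\ref{thm:main} therefore applies, with $c_n=0$ for all odd $n$. This proves Theorem~\ref{thm:false}(2).

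\section{Other roots of unity and other surfaces}\label{sect:general}

For $q=\E^{2k\pi\I/n}$ with $n$ coprime to $2k$, the proof of Proposition~\ref{prop:sum} applies to the torus with $\nu=4k$ and all entries of $A$ equal to $2k\pi\I$, and to the sphere with $\nu=2k$. Theorem~\ref{thm:analytic} then gives the growth rate $\vol(M_\phi)/4k\pi$ suggested in \cite{BWY1}, exactly along the classes of $n$ for which the dual sum is nonzero.

Three questions are not settled here. For $\phi\equiv\mathrm{Id}\bmod2$, we do not know whether the four terms of \eqref{eq:dual} can cancel at a hyperbolic character when $\theta_v=0$. For the four-puncture sphere, we have not shown that the dual sum is generically nonzero. Finally, we prove nothing for larger surfaces, where our method would need a geometric layered triangulation and an analogue of Proposition~\ref{prop:volume}. The statement to aim for there is Theorem~\ref{thm:main}, rather than Conjecture~\ref{con:BWY}.

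\end{document}
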